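\documentclass[oneside,reqno,10pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\sgn}{\mathrm{sign}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

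\title{Central derivatives of anticyclotomic twists for $\mathrm U(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Height formulas for special cycles produce non-trivial cycles only when a central derivative is known to be non-zero. For Shimura curves, classical theorems supply infinitely many character twists with this property. We prove such a theorem in degree three. Let $E/F$ be a CM extension and $\Pi$ a tempered, conjugate symplectic, cuspidal representation of $\GL_3(\A_E)$. Then infinitely many ring class twists of $L(s,\Pi)$ have a simple zero at the centre. This follows from an asymptotic formula, with a power saving, for the first moment of the central derivatives.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{San}, Sankaran identifies the Shimura lift of the arithmetic theta series of Kudla, Rapoport and Yang with a generating series of unitary cycles. On the generic fibre of the Shimura curve, these cycles consist of points with complex multiplication by the orders, of all conductors, in one imaginary quadratic field. Their Mordell--Weil components are governed by central derivatives of $L$-functions \cite{GZ,KRY}.

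A principal aim of Kudla's programme is to carry this picture to higher dimensions. For unitary groups of even rank, Li and Liu \cite{LL} proved a height formula under local conditions and a modularity hypothesis, which is addressed by Raum \cite{Ra}; see also \cite{Liu2}. Liu's conjecture on Fourier--Jacobi cycles \cite{Liu1} covers odd rank as well.

To use such a formula, one needs a central derivative that does not vanish. The root number can force a zero at the centre, but it cannot force the zero to be simple. For $L$-functions of degree one or two, simple zeros are known to occur among quadratic twists \cite{BFH,MM,FH} and among ring class twists \cite{Ro,CV,Te}. To our knowledge, no such theorem has been available for the character twists of a cuspidal representation of higher degree. This paper settles degree three, which is the case of Picard modular surfaces. Our family is the one underlying the unitary cycles above: the CM field is fixed, and the conductor varies.

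We now state the results. Let $F$ be a totally real field, $E/F$ a CM extension, and $\eta$ the associated quadratic character. A unitary cuspidal representation $\Pi$ of $\GL_3(\A_E)$ is \emph{conjugate symplectic} if its Galois conjugate is isomorphic to its contragredient and its central character restricts to $\eta$ on $\A_F^\times$. A \emph{ring class character} is a character $\nu$ of finite order of $\A_E^\times/E^\times\A_F^\times$. Its conductor $c(\nu)$ is an ideal of $F$, and we write $|c(\nu)|$ for its norm. The function $L(s,\Pi\otimes\nu)$ is real on the real axis, and has a functional equation under $s\mapsto1-s$ with sign $\sgn(\Pi\otimes\nu)=\pm1$.

\begin{maintheorem*}
Let $\Pi$ be a conjugate symplectic cuspidal representation of $\GL_3(\A_E)$ that is tempered at every place. Then there are infinitely many ring class characters $\nu$ such that
\[
L(\tfrac12,\Pi\otimes\nu)=0\qquad\text{and}\qquad L'(\tfrac12,\Pi\otimes\nu)>0 .
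\]
For every $\eps>0$ and all large $Q$, at least $Q^{1/2-\eps}$ of them have $Q\le|c(\nu)|\le2Q$. The conductors may be taken prime to any given non-zero ideal.
\end{maintheorem*}

Temperedness is known when $\Pi$ is a twist of a regular algebraic conjugate self-dual representation \cite{Ca}. The theorem therefore applies unconditionally to every cohomological form on a unitary group in three variables with cuspidal base change, after the usual twist by a character extending $\eta$. Positivity of the derivative is the sign predicted by the Riemann hypothesis, and by Beilinson's Hodge index conjecture. The theorem also applies to the degree six factor of a triple product $L$-function.

\begin{corollary}\label{cor:triple}
Let $\pi$ be generated by a non-CM Hilbert newform over $F$ whose weights are at least $2$ and of equal parity. Let $\chi$ be a unitary Hecke character of $E$ extending $\eta$, and let $\theta_{\chi\nu}$ be the automorphic induction of $\chi\nu$ to $\mathrm{PGL}_2(\A_F)$. Then $L(s,\Ad(\pi)\times\theta_{\chi\nu})$ has a simple zero at $s=\frac12$ for infinitely many ring class characters $\nu$.
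\end{corollary}

Central \emph{values} are better understood. Their non-vanishing for some character twist follows from the work of Gelbart, Rogawski and Soudry for $\mathrm U(3)$ \cite{GRS}, and Jiang and Zhang treat unitary groups in at most four variables \cite{JZ}. Those arguments use period integrals, which vanish when the sign is $-1$. Luo \cite{Luo} and Radziwi{\l}{\l} and Yang \cite{RY} treat Dirichlet twists on $\GL_3$ and $\GL_4$ over $\Q$. In their families the root numbers oscillate, and no zero is forced.

We deduce the main theorem from an asymptotic formula for the first moment, Theorem \ref{thm:moment}. There are about $Q^2$ ring class characters with $|c(\nu)|\asymp Q$, and each derivative is a sum of length $Q^3$. With our weights the main term has size $Q\log Q$, while orthogonality alone bounds the error by about $Q^{3/2}$.

The missing saving is easiest to describe when $F=\Q$. The error is a sum of Dirichlet coefficients $\lambda(\alpha)$ over integers $\alpha$ of $E$ whose imaginary part is a non-zero multiple of the conductor. That imaginary part has size at most about $Q^{3/2}$, so the cofactor has size at most about $Q^{1/2}$. We regard the cofactor as a new conductor. The functional equations for the corresponding twists then shorten the sum almost completely. Their root numbers are values of characters, with no Gauss sums left over, so orthogonality can be used a second time. Passing to the complementary divisor is the basic device of the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{CIS}. Young \cite{Yo} used it for the split analogue of our family.

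Sections \ref{sec:lines} and \ref{sec:L} set up the moment. Section \ref{sec:level} contains the estimate that comes from the functional equations. Sections \ref{sec:off} and \ref{sec:diag} treat the error term and the main term.

The paper supplies only the analytic half of a Gross--Zagier theorem. We prove no height formula, and the cycles that our simple zeros predict are not constructed here. The method also stops short of degree four, which is the first higher-dimensional case of \cite{LL}; see Remark \ref{rem:four}.

\subsection*{Notation}
\begin{itemize}
\item The rings of integers are $o_F$ and $o_E$, and $x\mapsto\bar x$ is the conjugation of $E/F$.
\item The letters $c,d,e,f,g,k,n,q,r$ denote non-zero ideals of $o_F$, and $p$ denotes a prime of $F$. Gothic letters denote non-zero ideals of $o_E$, with absolute norm $\Nm$. Thus $\Nm(co_E)=|c|^2$.
\item Fix $0\ne\delta\in o_E$ with $\bar\delta=-\delta$, and put $I(x)=(x-\bar x)/\delta$. Let $S$ be any finite set of primes of $F$ containing those that divide $2$, the discriminant of $E/\Q$, the norm of $\delta$, or the norm of the conductor of $\Pi$. \emph{All the ideals $c,d,e,f,g,k,q$ are prime to $S$.}
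\item We fix a uniformizer at each prime of $E$. Let $t_\fa$ be the corresponding finite idele generating $\fa$. For a Hecke character $\psi$, put $\psi(\fa)=\psi(t_\fa)$.
\item $L(s,\Pi)=\sum\lambda(\fm)\Nm\fm^{-s}$ has no archimedean factors. Temperedness gives $\lambda(\fm)\ll\Nm\fm^\eps$.
\item A \emph{test function} $V$ is a smooth function supported in a fixed compact subset of $(0,\infty)$, with Mellin transform $\widetilde V$. Fix a test function $\beta$ supported in $[\frac12,2]$ with $\sum_{j\in\Z}\beta(2^jx)=1$.
\item The small number $\eps>0$ may change from line to line. Implied constants depend on $\eps$, $\Pi$, $\delta$ and $S$. They depend polynomially on the supremum norms of finitely many derivatives of the test functions.
\end{itemize}

\section{Conductors of lines and ring class characters}\label{sec:lines}

\subsection{Lines}
Let $o_c=o_F+co_E$. Since $o_E/o_F$ is an invertible $o_F$-module, the following definition makes sense.

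\begin{definition}
A \emph{line} is an $o_F$-submodule $\ell\subset o_E$ of rank one. Its \emph{conductor} is the ideal $y(\ell)\subset o_F$, possibly zero, such that $o_F+\ell=o_F+y(\ell)o_E$. For an archimedean place $v$, let $\theta_v(\ell)\in\R/\pi\Z$ be the argument at $v$ of a non-zero element of $\ell$.
\end{definition}

\begin{lemma}\label{lem:lines}
Let $\ell$ be a line.
\begin{enumerate}
\item We have $\ell\subset o_c$ if and only if $c\mid y(\ell)$. Moreover $y(n\ell)=ny(\ell)$, and $y(\ell)=0$ if and only if $\ell\subset F$.
\item If $\ell\subset o_c$ and $p\mid c$, then $\ell o_E$ is either prime to $p$ or divisible by $p$.
\item If $D$ is the norm of the discriminant of $E/F$, then
\[
|y(\ell)|=D^{-1/2}\,\Nm(\ell o_E)^{1/2}\prod_{v\mid\infty}|2\sin\theta_v(\ell)| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2), a local generator of $\ell$ is congruent modulo $po_E$ to an element of $o_{F,p}$, which is either a unit or divisible by $p$. For (3), write $\ell=\alpha J$, with $\alpha\in E^\times$ and $J$ a fractional ideal of $F$. The elements $x-\bar x$ with $x\in o_E$ generate the different of $E/F$. Hence $(\alpha-\bar\alpha)Jo_E$ is the product of $y(\ell)$ and the different. Now take norms.
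\end{proof}

\subsection{Orthogonality}
Consider the open subgroup $H_c=\A_F^\times E_\infty^\times\widehat o_c^{\,\times}$ of $\A_E^\times$. Its index in $H_1$ is
\[
\rho(c)=|c|\prod_{p\mid c}\Bigl(1-\frac{\eta(p)}{|p|}\Bigr),\qquad\text{so that}\quad |c|^{1-\eps}\ll\rho(c)\ll|c|^{1+\eps}.
\]
The groups $G_c=\A_E^\times/E^\times H_c$ and $\Delta_c=(E^\times\cap H_c)/F^\times$ are finite. Put $h=|G_1|/|\Delta_1|$. Then $|G_c|=h\rho(c)|\Delta_c|$.

The proof will lead us to Hecke characters that are ramified in $S$ and at infinity. We group them as follows.

\begin{definition}
A \emph{type} is a unitary character $\xi$ of $H_1$ that is trivial on $o_{E,p}^\times$ for $p\notin S$, and whose restriction $\kappa$ to $\A_F^\times$ is $1$ or $\eta$. If $\xi$ has finite conductor $\mathfrak f_\xi\subset o_E$ and $\xi_v(z)=(z/|z|)^{j_v}$ for $v\mid\infty$, its \emph{size} is
\[
R(\xi)=\Nm\mathfrak f_\xi^{1/2}\prod_{v\mid\infty}(1+|j_v|).
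\]
Let $X(\xi,c)$ be the set of Hecke characters that agree with $\xi$ on $H_c$. Let $X^*(\xi,c)$ be the subset of those that lie in no $X(\xi,d)$ with $d$ a proper divisor of $c$.
\end{definition}

Outside $S$, a character in $X^*(\xi,c)$ has conductor $co_E$ in the usual sense. The set $X^*(1,c)$ consists of the ring class characters of conductor $c$. Since $\kappa$ is trivial on norms, every $\psi\in X(\xi,c)$ satisfies $\overline{\psi(t)}=\psi(\bar t)$.

\begin{lemma}\label{lem:orth}
For every idele $t$,
\begin{equation}\label{eq:orth}
\sum_{\psi\in X(\xi,c)}\psi(t)=h\rho(c)\sum_{\substack{\alpha\in E^\times/F^\times\\ \alpha^{-1}t\in H_c}}\xi(\alpha^{-1}t).
\end{equation}
Suppose that $t$ is a finite idele, generates an integral ideal $\fa$, and has component $1$ above each prime dividing $c$. Then the classes $\alpha$ in this sum correspond bijectively to the lines $\ell\subset o_c$ with $\ell o_E=\fa$. There are at most $|\Delta_1|$ of them.
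\end{lemma}

\begin{proof}
If $\xi$ is non-trivial on $\Delta_c$, both sides vanish. Otherwise $X(\xi,c)$ is a torsor under the dual of $G_c$. Both sides then equal $|G_c|\xi(\alpha^{-1}t)$ if $t\in\alpha H_c$, and vanish if $t\notin E^\times H_c$.

For the second statement, write
\begin{equation}\label{eq:azu}
\alpha^{-1}t=azu,\qquad a\in\A_{F,\mathrm{fin}}^\times,\quad z=\alpha_\infty^{-1},\quad u\in\widehat o_c^{\,\times}.
\end{equation}
Let $\ell$ be the product of $\alpha$ and the fractional ideal of $a$. Its completion is generated by $\alpha a=tu^{-1}$, so $\ell\subset o_c$ and $\ell o_E=\fa$. Conversely, any line with $\ell o_E=\fa$ has such a generator with $u\in\widehat o_E^{\,\times}$. The condition $\ell\subset o_c$ then says that $u\in\widehat o_c^{\,\times}$.
\end{proof}

\section{The twisted $L$-functions, and statement of the moment formula}\label{sec:L}

\subsection{Functional equations}
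The next lemma records how the $L$-function depends on a character of given type and conductor.

\begin{lemma}\label{lem:fe}
Let $\xi$ be a type of size $R$, with restriction $\kappa$. For $\psi\in X^*(\xi,c)$, the function $L(s,\Pi\otimes\psi)$ is entire and of polynomial growth in vertical strips. We have
\begin{gather}
L(s,\Pi\otimes\psi)=\sum_{(\fn,c)=1}\lambda_\xi(\fn)\psi(\fn)\Nm\fn^{-s}\qquad(\Re s>1),\notag\\
L(s,\Pi\otimes\psi)=w_\xi\,(\eta\kappa)(c)\,\psi(\fb_\xi)\,|c|^{3-6s}\gamma_\xi(s)\,\overline{L(1-\bar s,\Pi\otimes\psi)} .\label{eq:fe}
\end{gather}
Here $\lambda_\xi$, $w_\xi$, $\fb_\xi$ and $\gamma_\xi$ do not depend on $c$ or $\psi$, and have the following properties.
\begin{enumerate}
\item The Dirichlet series of $\lambda_\xi$ is an Euler product of degree at most three, with inverse roots of modulus at most $1$. We have $\lambda_\xi=\lambda$ on ideals prime to $S$.
\item We have $|w_\xi|=1$. The ideal $\fb_\xi$ is supported on $S$, and $\Nm\fb_\xi\ll R^6$.
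\item The function $\gamma_\xi$ is holomorphic for $\Re s<1$. It has modulus $1$ on $\Re s=\frac12$, and is $O(R^6|s|^{6[F:\Q]})$ on $\Re s=-\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
The analytic properties and the functional equation are due to Godement and Jacquet \cite{GoJ}. We compute the local factors with the additive character $x\mapsto\mathbf e(\mathrm{Tr}_{E/\Q}\,\delta x)$, where $\mathbf e$ is the standard character of $\A_\Q/\Q$. It is trivial on $\A_F$ and unramified outside $S$.

Let $p\notin S$. Write $\psi_p=\chi\psi^0$, where $\chi$ is unramified and extends $\kappa_p$, and $\psi^0$ is trivial on $F_p^\times$. The root number of $\psi^0$ is $1$. For inert $p$ this is the theorem of Fr\"ohlich and Queyrut \cite{FQ}. For split $p$ the two local root numbers are complex conjugates. Since $\Pi_p$ is unramified, the root number of $\Pi_p\otimes\psi_p$ is therefore $(\eta\kappa^3)(p)^{\mathrm{ord}_p c}$. If $p\mid c$, the local $L$-factor is $1$ and the conductor has norm $|p|^{6\,\mathrm{ord}_p c}$.

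At a prime $\fp$ above $S$, the characters of type $\xi$ are unramified twists of one another. The local $L$-factor is thus a fixed function of $\psi(\fp)\Nm\fp^{-s}$. The local root number is a constant times $\psi(\fp)^{a+3b}$, where $a$ is the conductor exponent of $\Pi_\fp\otimes\psi_\fp$ and $b\ge0$ is the level of the additive character. By \cite{BH}, $a\le3\,\mathrm{ord}_\fp\mathfrak f_\xi+O(1)$.

At an archimedean place, the $L$-factor is a product of three factors $\Gamma_{\mathbb C}(s+z)$, with $\Re z\ge0$ and $z\ll1+|j_v|$. These depend only on $\xi$. We take for $\gamma_\xi$ the quotient of the archimedean factors at $1-s$ and at $s$, multiplied by the contribution of the conductor in $S$ and of the discriminant. Statement (3) follows from $\Gamma(z+1)=z\Gamma(z)$.
\end{proof}

\subsection{The moment}

\begin{theorem}\label{thm:moment}
Let $\Pi$ be as in the main theorem. There is a constant $a>0$, depending only on $\Pi$ and $S$, with the following property. For every test function $W$ there is a constant $b(W)$ such that, for $Q\ge2$,
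\[
\sum_{(c,S)=1}\frac{W(|c|/Q)}{\rho(c)}\sum_{\substack{c(\nu)=c\\ \sgn(\Pi\otimes\nu)=-1}}L'(\tfrac12,\Pi\otimes\nu)
=a\,\widetilde W(1)\,Q\log Q+b(W)\,Q+O(Q^{5/6+\eps}).
\]
\end{theorem}

\begin{proof}[Reduction to two propositions]
A ring class character of conductor $c$ is trivial at infinity and unramified in $S$. The completed $L$-function is therefore $|c|^{3s}\Gamma_\Pi(s)L(s,\Pi\otimes\nu)$, where $\Gamma_\Pi(s)$ is the factor that completes $L(s,\Pi)$. Put
\[
\widetilde U(u)=\frac{\Gamma_\Pi(\frac12+u)}{u^2\,\Gamma_\Pi(\frac12)},\qquad
U(x)=\frac1{2\pi i}\int_{(1)}\widetilde U(u)x^{-u}\,du .
\]
If the sign is $-1$, moving the contour to $\Re u=-1$ and applying the functional equation gives
\[
L'(\tfrac12,\Pi\otimes\nu)=2\sum_{(\fm,c)=1}\frac{\lambda(\fm)\nu(\fm)}{\Nm\fm^{1/2}}\,U\Bigl(\frac{\Nm\fm}{|c|^3}\Bigr).
\]
By Lemma \ref{lem:fe} with $\xi=1$, the sign is $w_1\eta(c)\nu(\fb_1)$. Hence the sum in the theorem is $\Sigma(1,o_E)-w_1\Sigma(\eta,\fb_1)$, where
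\[
\Sigma(\kappa,\fb)=\sum_c\frac{\kappa(c)W(|c|/Q)}{\rho(c)}\sum_{(\fm,c)=1}\frac{\lambda(\fm)}{\Nm\fm^{1/2}}\,U\Bigl(\frac{\Nm\fm}{|c|^3}\Bigr)\sum_{\nu\in X^*(1,c)}\nu(\fb\fm).
\]
From now on, $(\kappa,\fb)$ is one of these two pairs. Lemma \ref{lem:orth} and M\"obius inversion give
\begin{equation}\label{eq:prim}
\sum_{\nu\in X^*(1,c)}\nu(\fb\fm)=h\sum_{de=c}\mu(e)\rho(d)\,\#\{\ell\subset o_d:\ \ell o_E=\fb\fm\}.
\end{equation}
Let $\Sigma^{\mathrm{diag}}$ be the contribution of the lines $\ell\subset F$, and $\Sigma^{\mathrm{off}}$ that of the other lines. They are evaluated in Propositions \ref{prop:diag} and \ref{prop:off}, which together prove the theorem.
\end{proof}

\begin{proof}[Proof of the main theorem and of Corollary \ref{cor:triple}]
Take $W\ge0$, non-zero and supported in $[1,2]$. Then the sum in Theorem \ref{thm:moment} is $\gg Q\log Q$ for large $Q$. Its terms are real, and the convexity bound gives $L'(\frac12,\Pi\otimes\nu)/\rho(c)\ll Q^{1/2+\eps}$. So at least $Q^{1/2-\eps}$ terms are positive. To make the conductors prime to a given ideal, enlarge $S$.

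For the corollary, $\Ad(\pi)$ is cuspidal \cite{GJ} and tempered \cite{Bl}. Its quadratic base change remains cuspidal because $3$ is odd \cite{AC}. Thus $\Pi=\Ad(\pi)_E\otimes\chi$ satisfies the hypotheses of the main theorem, and $L(s,\Pi\otimes\nu)=L(s,\Ad(\pi)\times\theta_{\chi\nu})$.
\end{proof}

\section{Sums of coefficients over orders}\label{sec:level}

In this section, we bound sums of $\lambda$ over the lines in an order, on average over its conductor. Absolute values are taken outside each inner sum, so that the estimates can later be used with arbitrary bounded weights.

\subsection{An estimate for characters}

\begin{lemma}\label{lem:level}
Let $\xi$ be a type of size $R$, let $r$ be divisible by all primes in $S$, and let $V$ be a test function. Given $\fa$ and $N>0$, put
\[
A(c)=\frac1{\rho(c)}\sum_{\psi\in X(\xi,c)}\psi(\fa)\sum_{(\fm,rc)=1}\lambda(\fm)\psi(\fm)V\Bigl(\frac{\Nm\fm}{N}\Bigr).
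\]
For $M\ge1$ and $P=(2+N)MR\,|r|\,\Nm\fa$, we have
\[
\sum_{\substack{|c|\le M\\ (c,\fa)=1}}|A(c)|\ll P^\eps\bigl(MN^{1/2}+(MR)^3\bigr).
\]
\end{lemma}

\begin{proof}
We may assume $N\gg1$, since otherwise the sums are empty. Each $\psi$ lies in $X^*(\xi,c_0)$ for a unique factorization $c=c_0k$. Fix $k$. If $\lambda_\xi^-$ is the Dirichlet inverse of $\lambda_\xi$, then
\[
\sum_{(\fm,rc)=1}\frac{\lambda(\fm)\psi(\fm)}{\Nm\fm^s}
=L(s,\Pi\otimes\psi)\sum_{\substack{\fh\mid(rk)^3\\ (\fh,c_0)=1}}\frac{\lambda_\xi^-(\fh)\psi(\fh)}{\Nm\fh^s}.
\]
We have $\sum_{\fh\mid(rk)^3}|\lambda_\xi^-(\fh)|\ll P^\eps$, so we may also fix $\fh$.

Apply Mellin inversion to $V$, move the contour to $\Re s=-\frac12$, and use \eqref{eq:fe}. Apart from the factor $\lambda_\xi^-(\fh)$, and a factor of modulus one that depends only on $\xi$ and $c_0$, the contribution of $\fh$ and $X^*(\xi,c_0)$ to $A(c)$ is
\begin{equation}\label{eq:dual}
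\frac1{\rho(c_0k)}\sum_{(\fn,c_0)=1}\overline{\lambda_\xi(\fn)}\,V^*(\fn,c_0)\sum_{\psi\in X^*(\xi,c_0)}\psi(t),
\qquad t=t_{\fb_\xi\fa\fh}\,\bar t_\fn .
\end{equation}
Here
\[
V^*(\fn,c_0)=\frac1{2\pi i}\int_{(-1/2)}\widetilde V(s)\Bigl(\frac N{\Nm\fh}\Bigr)^s|c_0|^{3-6s}\gamma_\xi(s)\,\Nm\fn^{s-1}\,ds .
\]
Estimating this integral on the lines $\Re s=\pm\frac12$ gives, uniformly in $c_0$,
\begin{equation}\label{eq:Vstar}
V^*(\fn,c_0)\ll\Bigl(\frac{N}{\Nm\fh\,\Nm\fn}\Bigr)^{1/2}\min\Bigl(1,\frac{N^*}{\Nm\fn}\Bigr),
\qquad N^*=\frac{(MR)^6\,\Nm\fh}{N}.
\end{equation}

The idele $t$ does not depend on $c_0$. We now fix $\fn$ and sum over $c_0$ prime to $\fa\fh\fn$. By M\"obius inversion and Lemma \ref{lem:orth},
\[
\sum_{|c_0|\le M}\frac1{\rho(c_0k)}\Bigl|\sum_{\psi\in X^*(\xi,c_0)}\psi(t)\Bigr|
\ll\frac{P^\eps}{|k|}\sum_{\ell o_E=\fb_\xi\fa\fh\bar\fn}\#\{d:\ |d|\le M,\ d\mid y(\ell)\}.
\]
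There are $O(1)$ lines on the right. Those with $y(\ell)\ne0$ contribute $O((P\,\Nm\fn)^\eps)$, by Lemma \ref{lem:lines}(3) and the divisor bound. By \eqref{eq:Vstar}, their total contribution to the sum of the absolute values of \eqref{eq:dual} is
\[
\ll\frac{P^\eps}{|k|}\Bigl(\frac{NN^*}{\Nm\fh}\Bigr)^{1/2}=\frac{P^\eps}{|k|}(MR)^3 .
\]

A line with $y(\ell)=0$ contributes $O(M)$. Such a line exists only if $\fb_\xi\fa\fh\bar\fn$ comes from $F$. The ideals $\fn$ with this property are the multiples $n\fn_0$ of a single ideal $\fn_0$ by ideals of $o_F$. Since $\Nm(n\fn_0)^{1/2}\ge|n|$, their total contribution is $O(P^\eps|k|^{-1}MN^{1/2})$. Summing over $|k|\le M$ completes the proof.
\end{proof}

\subsection{An estimate for lines}
We next remove the condition that the ideals be prime to the conductor, and insert the weights that will arise in Section \ref{sec:off}.

\begin{definition}\label{def:weight}
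Let $y_0\ne0$ be an ideal of $o_F$ supported on $S$, let $T_v\ge1$ for $v\mid\infty$, and let $\tau\in\R$. The associated \emph{angular weight} is
\[
\varphi(\ell)=\kappa\bigl(y(\ell)/y_0\bigr)\prod_{v\mid\infty}\beta\bigl(T_v|\sin\theta_v(\ell)|\bigr)\,|\sin\theta_v(\ell)|^{i\tau}
\]
if $y(\ell)$ is non-zero with $S$-part $y_0$, and $\varphi(\ell)=0$ otherwise. Its \emph{size} is $R=|y_0|\prod_vT_v$. We also count the constant function $1$ as an angular weight, with $R=1$ and $\tau=0$.
\end{definition}

Given $e$, $g$, $N\ge1$ and a test function $V$, put
\begin{equation}\label{eq:Lambda}
\Lambda_{e,g}(\ell)=
\begin{cases}
\lambda(\fm)V(\Nm\fm/N)&\text{if $g\ell o_E=\fb\fm$ with $\fm$ integral and prime to $e$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{proposition}\label{prop:level}
Let $\varphi$ be an angular weight of size $R$. For $M\ge1$ and $P=2MRN|eg|$,
\[
\sum_{|q|\le M}\Bigl|\sum_{\ell\subset o_q}\varphi(\ell)\Lambda_{e,g}(\ell)\Bigr|
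\ll(1+|\tau|)^{O(1)}P^\eps\Bigl(\frac{MN^{1/2}}{|g|}+(MR)^3\Bigr).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: common factors.} Let $n$ be the largest divisor of $q$ that divides $\ell o_E$, and write $q=nc$ and $\ell=n\ell'$. By Lemma \ref{lem:lines}, the conditions on $\ell'$ are exactly that $\ell'\subset o_c$ and that $\ell'o_E$ be prime to $c$. We have $\varphi(\ell)=\pm\varphi(\ell')$, with a sign that depends only on $n$.

Fix $n$, and put $r=egn\prod_{p\in S}p$. Write $\ell'o_E=\fa\fm'$, where $\fa$ is supported on the primes dividing $r$ and $\fm'$ is prime to $r$. There are $O(P^\eps)$ possibilities for $\fa$, and we fix one. Then $\Lambda_{e,g}(\ell)$ is a constant of size $O(P^\eps)$ times $\lambda(\fm')V(\Nm\fm'/N')$, where $N'\ll N/|gn|^2$. We must therefore estimate
\begin{equation}\label{eq:reduced}
\sum_{\substack{|c|\le M/|n|\\ (c,\fa)=1}}\ \Bigl|\sum_{(\fm',rc)=1}\lambda(\fm')V\Bigl(\frac{\Nm\fm'}{N'}\Bigr)\sum_{\substack{\ell'\subset o_c\\ \ell'o_E=\fa\fm'}}\varphi(\ell')\Bigr| .
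\end{equation}

Put $t=t_{\fa\fm'}$. Its component $t_S$ above $S$ is fixed. We shall find a function $\Phi=\sum_\xi\widehat\Phi(\xi)\xi$ on $H_1$, where $\xi$ runs over types, with two properties. First, $\Phi$ is independent of $c$ and $\fm'$, and $\varphi(\ell')=\Phi(\alpha^{-1}t)$ when $\alpha$ corresponds to $\ell'$ in Lemma \ref{lem:orth}. Second,
\begin{equation}\label{eq:l1}
\sum_\xi|\widehat\Phi(\xi)|\,R(\xi)^\sigma\ll(1+|\tau|)^{O(1)}R^\sigma\qquad(0\le\sigma\le4).
\end{equation}
Granting this, \eqref{eq:orth} and Lemma \ref{lem:level} bound \eqref{eq:reduced} by
\[
(1+|\tau|)^{O(1)}P^\eps\Bigl(\frac{MN^{1/2}}{|g|\,|n|^2}+\frac{(MR)^3}{|n|^3}\Bigr).
\]
The proposition follows on summing over $n$.

\emph{Step 2: the function $\Phi$.} If $\varphi=1$, take $\Phi=1$. Otherwise, for an integral element $x\in\prod_{p\in S}E_p^\times$, put $\Phi_S(x)=\kappa_S(I(x))$ if the local lines generated by $x$ have conductor $y_0$, and $\Phi_S(x)=0$ if not. For $x\in E_\infty^\times$, put
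\[
\Phi_\infty(x)=\prod_{v\mid\infty}\kappa_v(I(x_v))\,\beta(T_v|\sin\arg x_v|)\,|\sin\arg x_v|^{i\tau}.
\]
For $a\in\A_{F,\mathrm{fin}}^\times$, $z\in E_\infty^\times$ and $u\in\widehat o_E^{\,\times}$, define
\[
\Phi(azu)=\kappa(a)\,\Phi_S(t_Su_S^{-1})\,\Phi_\infty(z^{-1}).
\]
This is well defined, transforms by $\kappa$ under $\A_F^\times$, and is invariant under the units outside $S$. As $H_1/\A_F^\times$ is compact, $\Phi$ has a Fourier expansion in types.

In the notation of \eqref{eq:azu}, the ideal $y(\ell')$ is generated outside $S$ by $I(\alpha a)=I(\alpha)a$. If $I(\alpha)\ne0$, then $\kappa(I(\alpha))=1$. The value of $\kappa$ on the prime-to-$S$ part of $y(\ell')$ is therefore
\[
\kappa(a)\,\kappa_S(I(\alpha a))\,\kappa_\infty(I(\alpha)).
\]
Since $(\alpha a)_S=t_Su_S^{-1}$ and $\alpha_\infty=z^{-1}$, we obtain $\varphi(\ell')=\Phi(\alpha^{-1}t)$.

\emph{Step 3: the Fourier coefficients.} It suffices to prove \eqref{eq:l1} one place at a time. At $v\mid\infty$, the factor of $\Phi$ is a smooth function of the angle. Its support has measure $O(T_v^{-1})$, and its $m$-th derivative is $O((T_v(1+|\tau|))^m)$. Its $j$-th Fourier coefficient is thus
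\[
\ll T_v^{-1}\Bigl(1+\frac{|j|}{T_v(1+|\tau|)}\Bigr)^{-6},
\]
which gives the required bound.

At $p\in S$, write $t_p=\varpi^it'$, where $\varpi$ is a uniformizer of $F_p$ and $t'$ is integral and not divisible by $\varpi$. Put $j=\mathrm{ord}_py_0-i$. The factor of $\Phi$ vanishes if $j<0$. Otherwise it is supported on the units $u$ with $t'u^{-1}\in o_{F,p}+p^jo_{E,p}$. This set is empty or is one coset of the unit group of that order: if $j>0$, then $t'$ must be a unit, as in Lemma \ref{lem:lines}(2).

Choose $j_0\ge1$ such that $\kappa_p$ is trivial on $1+p^{j_0}$. The factor is invariant under $1+p^{j+j_0}o_{E,p}$ and transforms by $\kappa_p$ under $o_{F,p}^\times$. Its support meets $O(1)$ cosets of the product of these two groups. Its restriction to each coset has Fourier coefficients of total absolute value at most $1$. The characters that occur have conductor dividing $p^{j+j_0}o_{E,p}$, and $j\le\mathrm{ord}_py_0$. This proves \eqref{eq:l1}.
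\end{proof}

\section{Proof of main theorem: The off-diagonal terms}\label{sec:off}

\begin{proposition}\label{prop:off}
We have $\Sigma^{\mathrm{off}}(\kappa,\fb)\ll Q^{5/6+\eps}$.
\end{proposition}

\begin{proof}
For test functions $W,V$ and $N\ge1$, put
\[
\mathcal O=\sum_{d,e}\mu(e)\kappa(de)\frac{\rho(d)}{\rho(de)}W\Bigl(\frac{|de|}Q\Bigr)
\sum_{(\fm,de)=1}\ \sum_{\substack{\ell\subset o_d,\ \ell\not\subset F\\ \ell o_E=\fb\fm}}\lambda(\fm)V\Bigl(\frac{\Nm\fm}N\Bigr).
\]
We claim that
\begin{equation}\label{eq:claim}
\mathcal O\ll(QN)^\eps\bigl(N^{3/4}+Q^{1/3}N^{2/3}\bigr).
\end{equation}
To deduce the proposition, substitute \eqref{eq:prim}, insert the partition $\sum\beta(\Nm\fm/N)=1$ over $N=1,2,4,\dots$, and open the integral defining $U$. This expresses $\Sigma^{\mathrm{off}}$ through sums $\mathcal O$ with test functions $W(x)x^{3u}$ and $\beta(x)x^{-1/2-u}$. They are weighted by $N^{-1/2}(Q^3/N)^u\widetilde U(u)$, which decays rapidly on vertical lines. Take $\Re u=\eps$ if $N\le Q^3$, and $\Re u=1$ otherwise. Then \eqref{eq:claim} gives the stated bound.

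\emph{Freeing the variable $d$.} For squarefree $e$,
\[
\frac{\rho(d)}{\rho(de)}=\frac1{\rho(e)}\sum_{f\mid(d,e)}\frac{\mu(f)\eta(f)}{|f|}.
\]
By Lemma \ref{lem:lines}(2), the condition $(\fm,d)=1$ is detected by $\sum\mu(g)$, the sum being over the ideals $g$ of $o_F$ that divide both $d$ and $\fm$. Such a $g$ is prime to $e$, and hence to $f$. Replacing $d$ by $fgd$ and $\ell$ by $g\ell$, we obtain
\begin{equation}\label{eq:efg}
\mathcal O\ll Q^\eps\sum_{|eg|\ll Q}\ \sum_{f\mid e}\frac{|J(e,f,g)|}{|ef|},
\end{equation}
where
\[
J(e,f,g)=\sum_d\kappa(d)W\Bigl(\frac{|efgd|}Q\Bigr)\sum_{\substack{\ell\subset o_{fd}\\ \ell\not\subset F}}\Lambda_{e,g}(\ell).
\]
We bound $J=J(e,f,g)$ in two ways, in terms of
\[
Z_1=\frac Q{|eg|}\qquad\text{and}\qquad Z_2=\frac{|ef|\,N^{1/2}}Q .
\]

\emph{The original conductor.} The ideal $q=fd$ has $|q|\ll Z_1$. The lines $\ell\subset F$ may be restored at a cost of $O(N^{1/2+\eps}/|g|)$ for each $q$. Proposition \ref{prop:level} with $\varphi=1$ then gives
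\begin{equation}\label{eq:J}
J\ll(QN)^\eps\Bigl(\frac{ZN^{1/2}}{|g|}+Z^3\Bigr)
\end{equation}
with $Z=Z_1$.

\emph{The complementary conductor.} Since $y(\ell)\ne0$, we can write $y(\ell)=dqy_0$, where $y_0$ is supported on $S$ and $q$ is prime to $S$. The condition $\ell\subset o_{fd}$ says that $f\mid q$. Summing over $q$ in place of $d$ gives
\[
J=\sum_{y_0}\ \sum_{f\mid q}\kappa(q)\sum_{\ell\subset o_q}\kappa\bigl(y(\ell)/y_0\bigr)\,W\Bigl(\frac{|efg\,y(\ell)|}{Q\,|qy_0|}\Bigr)\Lambda_{e,g}(\ell),
\]
where $\ell$ is restricted to lines whose conductor is non-zero with $S$-part $y_0$.

For each $v\mid\infty$, insert the partition $\sum\beta(T_v|\sin\theta_v(\ell)|)=1$ over $T_v=1,2,4,\dots$. With $\fm$ as in \eqref{eq:Lambda}, Lemma \ref{lem:lines}(3) shows that $|g\,y(\ell)|$ is a constant times $\Nm\fm^{1/2}\prod_v|\sin\theta_v(\ell)|$. The support of $W$ therefore forces
\[
|q|\,R\ll Z_2,\qquad R=|y_0|\prod_vT_v .
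\]
In particular, only $O((QN)^\eps)$ choices of $y_0$ and $(T_v)$ occur.

Keep this restriction on $q$, and apply Mellin inversion to $W$ on the imaginary axis. The resulting power $i\tau$ of its argument has three factors. One has modulus one and is independent of $\ell$. The second is $\Nm\fm^{i\tau/2}$, which we absorb into $V$. The third is $\prod_v|\sin\theta_v(\ell)|^{i\tau}$, which completes an angular weight of size $R$. We may now apply Proposition \ref{prop:level} with $M\ll Z_2/R$. Since $\widetilde W$ decays rapidly, \eqref{eq:J} also holds with $Z=Z_2$.

\emph{Conclusion.} We use \eqref{eq:J} with $Z=\min(Z_1,Z_2)$. Since $f\mid e$, we have
\[
Z_1Z_2=\frac{|f|\,N^{1/2}}{|g|},\qquad Z_1\le\frac Q{|fg|}.
\]
Consequently
\[
\frac{ZN^{1/2}}{|fg|}\le\frac{(Z_1Z_2)^{1/2}N^{1/2}}{|fg|}\le\frac{N^{3/4}}{|g|^{3/2}},
\qquad
\frac{Z^3}{|f|}\le\frac{Z_1^{1/3}(Z_1Z_2)^{4/3}}{|f|}\le\frac{Q^{1/3}N^{2/3}}{|g|^{5/3}} .
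\]
In \eqref{eq:efg}, the sum over $g$ now converges, and the remaining sum $\sum_e\sum_{f\mid e}|e|^{-1}$ is $O(Q^\eps)$. This proves \eqref{eq:claim}.
\end{proof}

\begin{remark}\label{rem:four}
In degree $m$, the term $(MR)^3$ of Lemma \ref{lem:level} becomes $(MR)^m$, and the relevant length is $N=Q^m$. For $m=4$, the original and complementary conductors both have size $Q$, and the functional equation returns a sum of the same length. Neither step gains anything, so degree four requires a further idea.
\end{remark}

\section{Proof of main theorem: The diagonal terms}\label{sec:diag}

Let $L^S(s,\Pi,\As)$ be the partial Asai $L$-function. It is an Euler product of degree nine over $F$, whose coefficient at a prime $p\notin S$ is $\lambda(po_E)$. Because the central character of $\Pi$ restricts to $\eta$, we have the following known result.

\begin{theorem}\label{thm:asai}
The function $L^S(s,\Pi,\As)$ is holomorphic for $\Re s>\frac12$, has polynomial growth in vertical strips there, and does not vanish at $s=1$.
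\end{theorem}

Holomorphy is due to Flicker and Zinoviev \cite{Fl,FZ}, and non-vanishing to Shahidi \cite{Sh}. The growth estimate follows from \cite{GS}, the functional equation and the Phragm\'en--Lindel\"of principle. See \cite{GrS} for a complete account of this $L$-function.

\begin{proposition}\label{prop:diag}
There are constants $a>0$ and $b(W)$, with $a$ independent of $W$, such that
\[
\Sigma^{\mathrm{diag}}(1,o_E)=a\,\widetilde W(1)\,Q\log Q+b(W)\,Q+O(Q^{2/3+\eps}),
\qquad
\Sigma^{\mathrm{diag}}(\eta,\fb_1)\ll Q^{2/3+\eps}.
\]
\end{proposition}

\begin{proof}
There is one line $\ell\subset F$ with $\ell o_E=\fb\fm$ if $\fb\fm$ comes from $F$, and none otherwise. Such a line lies in every $o_d$. Put $\vartheta(c)=\rho(c)^{-1}\sum_{de=c}\mu(e)\rho(d)$. This function is multiplicative and non-negative, and $\vartheta(p^j)=1+O(|p|^{-1})$. By \eqref{eq:prim} and Mellin inversion,
\begin{equation}\label{eq:diag}
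\Sigma^{\mathrm{diag}}(\kappa,\fb)=\frac h{(2\pi i)^2}\int_{(\eps)}\int_{(2)}\widetilde W(w+3u)\,\widetilde U(u)\,Q^{w+3u}\,\mathcal D(u,w)\,dw\,du,
\end{equation}
where
\[
\mathcal D(u,w)=\sum_c\frac{\kappa(c)\vartheta(c)}{|c|^w}\sum_{\substack{(\fm,c)=1\\ \fb\fm\text{ comes from }F}}\frac{\lambda(\fm)}{\Nm\fm^{1/2+u}} .
\]

Put $B_p(z)=\sum_{j\ge0}\lambda(p^jo_E)|p|^{-jz}$. At $p\notin S$, the Euler factor of $\mathcal D$ is
\[
B_p(1+2u)+\sum_{j\ge1}\kappa(p)^j\vartheta(p^j)|p|^{-jw}.
\]
Comparing linear terms and using temperedness, we find
\begin{equation}\label{eq:factor}
\mathcal D(u,w)=L^S(1+2u,\Pi,\As)\,L^S(w,\kappa)\,C(u,w).
\end{equation}
Here $C$ includes the factors in $S$. It is an Euler product that converges absolutely and is bounded for $\Re u\ge-\frac16$ and $\Re w\ge\frac23$.

Move the $w$-contour in \eqref{eq:diag} to $\Re w=\frac23$. The new integral is $O(Q^{2/3+\eps})$. If $\kappa=\eta$, no pole is crossed, and the second assertion follows.

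Suppose that $\kappa=1$ and $\fb=o_E$. We then cross the pole of $\zeta_F^S(w)$, with residue $r_S>0$. In the resulting integral, move the $u$-contour to $\Re u=-\frac16$, as Theorem \ref{thm:asai} allows. The new integral is $O(Q^{1/2})$. Since $\widetilde U(u)=u^{-2}(1+O(u))$, the residue at $u=0$ has the asserted form, with
\[
a=3h\,r_S\,L^S(1,\Pi,\As)\,C(0,1).
\]

It remains to show that $a>0$. Let $p$ be any prime of $F$, and let $\chi$ be an unramified unitary character of $E_p^\times/F_p^\times$. The factor $L(s,\Pi_p\otimes\chi)$ is real for real $s$, by conjugate self-duality. It has no zeros, has no poles for $s>0$ by temperedness, and tends to $1$ as $s\to\infty$. It is therefore positive for $s>0$. Averaging over $\chi$ retains exactly the ideals $p^jo_E$, so
\[
B_p(2s)=\int L(s,\Pi_p\otimes\chi)\,d\chi>0\qquad(s>0).
\]
Thus every Euler factor of $\mathcal D(u,w)$ is positive for real $u\ge0$ and $w\ge1$. It follows that every factor of the absolutely convergent product $C(0,1)$ is non-zero, and $a\ne0$ by Theorem \ref{thm:asai}. Finally, \eqref{eq:factor} shows that $L^S(1+2u,\Pi,\As)\,C(u,w)>0$ for $u>0$ and $w>1$. Letting $(u,w)\to(0,1)$ gives $a>0$.
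\end{proof}

\end{document}
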